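\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Uu}{\mathcal U}
\newcommand{\G}{\Gamma}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Higher Teichm\"uller spaces for graph manifolds]{Order preserving representations and higher Teichm\"uller spaces for graph manifolds}
\author{Claude}
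\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce order preserving representations of graph manifold groups. They are assembled from Hitchin representations of the base surfaces according to alternating sign matrices. We show that they form entire connected components of the variety of representations into $\SL_n(\RR)$, that these components are cells modulo conjugation, and that they consist of faithful quasi-isometric embeddings. We deduce that a closed graph manifold is nonpositively curved if and only if a finite cover has a higher Teichm\"uller space consisting of quasi-isometric embeddings. When all charges vanish we also obtain such spaces in the Hermitian group $\SO(3,2)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed aspherical manifold and $G$ a semisimple Lie group. A connected component of $\Hom(\pi_1(M),G)$ which consists of discrete and faithful representations is called a \emph{higher Teichm\"uller space}. If $M$ is a hyperbolic surface there are many of them, notably the Hitchin components in $\SL_n(\RR)$ for every $n$ \cite{Hitchin,Labourie,FG} and the components of maximal representations in groups of Hermitian type \cite{BIW}. Behind both families stands an order. This point of view was developed by Ben Simon, Burger, Hartnick, Iozzi and Wienhard \cite{BBHIW1,BBHIW2}. They characterized hyperbolizations as order preserving homomorphisms, and proved that order preserving representations into a Hermitian group form a closed set of discrete and faithful representations.

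In dimension at least three examples are scarce, and finding more is one of the problems raised in \cite{Wienhard}. Apart from locally rigid lattices, the known sources are convex projective geometry \cite{Benoist3} and pseudo-hyperbolic geometry \cite{Barbot,BK}. For a $3$-manifold they yield components in $\PGL_4(\RR)$ and $\operatorname{PO}(3,q)$. To our knowledge, no closed $3$-manifold was known to have higher Teichm\"uller spaces containing Zariski dense representations into $\SL_n(\RR)$ for arbitrarily large $n$. For graph manifolds, which have no properly convex projective structure \cite{Benoist4}, we know of no earlier example in any group.

We construct here analogues of the Hitchin components for graph manifolds. Their fundamental groups act on a natural partially ordered set, and we ask that a representation turn this order into the inclusion order on simplicial cones. Under suitable hypotheses on the Seifert pieces this condition is both closed and open. Up to finite covers it can be satisfied precisely when the manifold is nonpositively curved.

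\subsection{Graph manifolds and orders}\label{sec:1.1}
By a \emph{graph manifold} we mean a closed connected orientable irreducible $3$-manifold which is not geometric and all of whose JSJ pieces are Seifert fibered. A representation $\rho$ of its fundamental group by matrices of determinant $\pm1$ is a \emph{quasi-isometric embedding} if $\log\|\rho(\gamma)\|\geq\epsilon|\gamma|-C$ for some $\epsilon,C>0$, where $|\gamma|$ is the word length. It is then discrete, and it is faithful since the group is torsion free.

\begin{thm}\label{thm:npc}
For a graph manifold $M$ the following are equivalent:
\begin{enumerate}
\item $M$ carries a Riemannian metric of nonpositive curvature.
\item For every sufficiently large $n\equiv3\pmod 6$ there are a finite cover $M'$ of $M$ and a connected component of $\Hom(\pi_1(M'),\SL_n(\RR))$ which consists of faithful quasi-isometric embeddings, and in which the Zariski dense representations are dense.
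\item Some finite index subgroup of $\pi_1(M)$ has a representation into some $\SL_n(\RR)$ which is a quasi-isometric embedding.
\end{enumerate}
\end{thm}

We call a graph manifold \emph{simple} if its pieces are products $M_v=\Sigma_v\times S^1$, where $\Sigma_v$ is a compact oriented surface with $\chi(\Sigma_v)<0$. We orient the circles so that the product orientations agree with that of $M$. Every graph manifold has a simple finite cover in which all $\Sigma_v$ have positive genus \cite[Lemma~2.1]{KL}.

Let $M$ be simple, $\G=\pi_1(M)$, and let $\Tt$ be the Bass--Serre tree of the decomposition. The stabilizer of a vertex is $\G_v=F_v\times\langle t_v\rangle$, where $F_v\cong\pi_1(\Sigma_v)$ and $t_v$ is the fiber. Edges are oriented, and $\bar e$ is the reverse of $e$. If $e$ goes from $v$ to $w=w(e)$, then $\G_e\cong\ZZ^2$ is generated by $t_v$ and a positively oriented boundary element $d_e\in F_v$, and
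\[
t_w=d_e^{\,b_e}\,t_v^{\,c_e}\qquad\text{with}\quad b_e=b_{\bar e}\neq0.
\]
Let $E_v$ be a set of representatives of the $\G_v$-orbits of edges with origin $v$. The \emph{charge} of $v$ is $k_v:=\sum_{e\in E_v}c_e/b_e$.

An edge $e$ points into a half-tree $H(e)$, and we obtain a $\G$-invariant partial order on the edges by setting
\[
e'\preceq e\quad\text{if}\quad H(e')\subset H(e).
\]
It is generated by the relations $e'\preceq\bar e$, where $e\neq e'$ have the same origin.

\subsection{Alternating sign matrices and order preserving representations}\label{sec:1.2}
An \emph{alternating sign matrix} \cite{MRR} is a square matrix in which the nonzero entries of each row and each column read $+1,-1,\dots,-1,+1$. Their number in a row is odd, and the first row has exactly one. We say that two rows \emph{overlap} if they have nonzero entries in a common column.

\begin{defi}\label{def:pattern}
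Let $N\geq3$ be odd. A \emph{pattern} on $M$ is a $\G$-invariant family $A=(A^e)$ of $N\times N$ alternating sign matrices, with $A^{\bar e}$ the transpose of $A^e$, such that:
\begin{enumerate}
\item the number $m_{v,i}$ of nonzero entries in row $i$ of $A^e$ depends only on $i$ and on the origin $v$ of $e$;
\item for every $v$ and $i<N$, rows $i$ and $i+1$ overlap in $A^e$ for some $e\in E_v$;
\item the first two rows overlap in every $A^e$.
\end{enumerate}
\end{defi}

All $A^e$ have the same number $n$ of nonzero entries, and $n$ is odd. We work in the group $\SL_n^\pm(\RR)=\SL_n(\RR)\times\{\pm1\}$. The projection $\rho\mapsto(\det\rho)\rho$ identifies each component of $\Hom(\G,\SL^\pm_n(\RR))$ with a component of $\Hom(\G,\SL_n(\RR))$.

\begin{defi}\label{def:op}
A representation $\rho\colon\G\to\SL_n^\pm(\RR)$ is \emph{adapted} to $A$ if:
\begin{enumerate}
\item each $\rho(t_v)$ is diagonalizable with eigenvalues $\exp\alpha_{v,1}<\dots<\exp\alpha_{v,N}$, and $F_v$ acts on the $i$-th eigenspace $W_{v,i}$ by the product of a positive character and a Hitchin representation;
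\item $\dim(W_{v,i}\cap W_{w,j})=|A^e_{ij}|$ for every edge $e$ from $v$ to $w$.
\end{enumerate}
It is \emph{order preserving} if moreover there is an equivariant choice of rays $R^e_{ij}$ in the lines $W_{v,i}\cap W_{w,j}$ such that $R^{\bar e}_{ji}=A^e_{ij}R^e_{ij}$ and such that the simplicial cones $C(e):=\sum_{i,j}R^e_{ij}$ satisfy
\[
e'\preceq e\quad\Longrightarrow\quad C(e')\subset C(e).
\]
We denote the set of order preserving representations by $\Oo_A$.
\end{defi}

Whether such representations exist is a linear problem. A \emph{weight system} for $A$ is a $\G$-invariant family of real numbers $\alpha_{v,1}<\dots<\alpha_{v,N}$ such that $\sum_im_{v,i}\alpha_{v,i}=0$ and
\begin{equation}\label{eq:weights}
\sum_{e\in E_v}\frac1{b_e}\sum_j|A^e_{ij}|\,\alpha_{w(e),j}=k_v\,m_{v,i}\,\alpha_{v,i}\qquad\text{for all }v,i.
\end{equation}

\begin{thm}\label{thm:main}
Let $A$ be a pattern on a simple graph manifold. Then $\Oo_A$ is not empty if and only if $A$ has a weight system. In this case:
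\begin{enumerate}
\item $\Oo_A$ is a connected component of $\Hom(\G,\SL^\pm_n(\RR))$.
\item Every $\rho\in\Oo_A$ is a faithful quasi-isometric embedding.
\item The quotient of $\Oo_A$ by conjugation is homeomorphic to a Euclidean space of dimension at least $(n-1)/2$.
\item Every $\rho\in\Oo_A$ is absolutely irreducible on every finite index subgroup. If some $\Sigma_v$ has positive genus, then the Zariski closure of $\rho(\G)$ contains $\SL_n(\RR)$ for a dense set of $\rho\in\Oo_A$.
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item The main content of Theorem~\ref{thm:npc} is (1)$\Rightarrow$(2). Liu \cite{Liu} proved that (1) holds if and only if $\pi_1(M)$ virtually embeds in a right-angled Artin group. This provides discrete and faithful representations, but says nothing about their deformations. The implication (3)$\Rightarrow$(1) is a variant of known obstructions \cite{Leeb,Douba}.
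\item Nested regions attached to positive representations of free groups appear in the work of Burelle and Treib \cite{BT}. Ping-pong with commuting singular elements was used by Wang \cite{Wang} to represent right-angled Artin groups in higher rank.
\item One can avoid the cover in Theorem~\ref{thm:npc} by inducing to the disconnected group $\SL_n(\RR)\wr S_d$, where $d$ is its degree. We do not decide whether a graph manifold without nonpositive curvature can have a higher Teichm\"uller space. By the theorem, such a space would contain no quasi-isometric embedding.
\end{enumerate}
\end{rem}

\subsection{Vanishing charges and a Hermitian group}
No cover is needed if all charges vanish. This is the case, for instance, for two copies of $(\text{one-holed torus})\times S^1$ glued by exchanging fiber and boundary curve.

\begin{cor}\label{cor:chargeless}
Let $M$ be a simple graph manifold with $k_v=0$ for all $v$. Then $M$ has a higher Teichm\"uller space in $\SL_n(\RR)$ for every $n=2r^2+2r+1$, $r\geq1$. It also has one in $\SO(3,2)$, all of whose points are Zariski dense. All these spaces consist of quasi-isometric embeddings.
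\end{cor}

The mapping class group of a surface acts properly on maximal representations into $\operatorname{Sp}_4(\RR)$ \cite{WienhardMCG}, a group locally isomorphic to $\SO(3,2)$. General discrete and faithful representations behave differently.

\begin{cor}\label{cor:twist}
Let $S$ be a closed oriented surface of genus at least three. Every bounding pair map of $S$ fixes the conjugacy class of a Zariski dense, discrete and faithful representation $\pi_1(S)\to\SO(3,2)$.
\end{cor}

\subsection{Organization of the article}
Section~\ref{sec:hitchin} recalls what we need about Hitchin representations of surfaces with boundary and derives four lemmas on the eigenvectors of boundary elements. Section~\ref{sec:op} contains the proof of Theorem~\ref{thm:main}. In Section~\ref{sec:weights} we solve the equations \eqref{eq:weights}, first for vanishing charges and then under the assumption of nonpositive curvature. This proves the two corollaries and Theorem~\ref{thm:npc}.

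\section{Hitchin representations and cones}\label{sec:hitchin}

\subsection{Positivity}
Let $\Sigma$ be a compact connected oriented surface with $\chi(\Sigma)<0$ and $b\geq1$ boundary components, and $F=\pi_1(\Sigma)$. Let $\Pp$ be the set of boundary components of the universal cover. For $c\in\Pp$, let $d_c$ be the positively oriented generator of its stabilizer and $d_c^\pm\in\partial F$ its attracting and repelling fixed points. If $c\neq c'$, then $d_c^+,d_{c'}^-,d_{c'}^+,d_c^-$ are cyclically ordered.

Let $m$ be odd, and consider the open set of representations $F\to\SL_m(\RR)$ for which each $d_c$ has $m$ distinct positive eigenvalues. Such a representation $\sigma$ is \emph{Hitchin} if it can be joined within this set to the $(m-1)$-st symmetric power of the holonomy of a hyperbolic structure with geodesic boundary \cite[\S9]{LM}. For $m=1$ this is the trivial representation.

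A matrix is \emph{totally positive} if all its minors are positive. For a triangular matrix one requires this only of the minors which are not forced to vanish. For $m\geq3$, a Hitchin representation extends to a Hitchin representation of the double of $\Sigma$ \cite[\S9]{LM}, and the following facts are known.

\begin{enumerate}
\item[(H1)] There is an equivariant map $\xi=(\xi^1,\dots,\xi^{m-1})$ from $\partial F$ to the space of complete flags, which sends $d_c^\pm$ to the attracting flag of $\sigma(d_c)^{\pm1}$ and is positive \cite{Labourie,FG}. Thus, if $x_1,x_2,x_3,x_4$ are cyclically ordered, there is a basis in which $E=\xi(x_1)$ and $E'=\xi(x_4)$ are the flags fixed by the upper and the lower triangular matrices, and
\[
\xi(x_2)=LE,\qquad \xi(x_3)=LL'E
\]
with $L,L'$ lower unipotent and totally positive.
\item[(H2)] The representation is Anosov \cite{Labourie}. In particular $\log\|\sigma(g)\|\geq\epsilon|g|-C$. If $g_k\to x$ and $g_k^{-1}\to y$ with $x,y\in\partial F$, then every limit of $\sigma(g_k)/\|\sigma(g_k)\|$ has image $\xi^1(x)$ and kernel $\xi^{m-1}(y)$.
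\item[(H3)] The eigenvalues of the boundary elements define a map from the conjugacy classes of Hitchin representations onto the product of $b$ open Weyl chambers. It is a trivial bundle whose fiber is a Euclidean space of dimension $(m^2-1)|\chi(\Sigma)|-(m-1)b\geq m-1$; see \cite{FG,BD,Zhang}.
\end{enumerate}

We also use Fischer's inequality \cite[Chapter~1]{Pinkus}: the determinant of a totally positive matrix $T$ is smaller than the product of any proper leading principal minor and the complementary minor. In particular $\det T<\prod_jT_{jj}$ if $m>1$.

\begin{lemma}\label{lem:tp}
Let $\sigma$ be Hitchin and $c\neq c'$. Order an eigenbasis of $\sigma(d_c)$ by decreasing eigenvalues and an eigenbasis of $\sigma(d_{c'})$ by increasing eigenvalues. The matrix which expresses the second basis in the first is totally positive up to the signs of its rows and columns. Moreover, $\sigma$ is absolutely irreducible on every finite index subgroup.
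\end{lemma}

\begin{proof}
Apply (H1) to $d_c^+,d_{c'}^-,d_{c'}^+,d_c^-$. By \cite[Theorem~8.7]{Lusztig} we have $L'E=UE'$ with $U$ upper unipotent and totally positive. Then $LU$ is totally positive and maps $(E,E')$ to $(\xi(d_{c'}^-),\xi(d_{c'}^+))$. Hence its columns are the eigenvectors of $\sigma(d_{c'})$ in the stated order.

A nonzero complex subspace invariant under a finite index subgroup is spanned by eigenvectors of $\sigma(d_c)$. It also contains an eigenvector of $\sigma(d_{c'})$, none of whose coordinates vanishes. So it is the whole space.
\end{proof}

\subsection{Nested cones}
A \emph{ray system} for $\sigma$ is an equivariant choice of rays $R^c_1,\dots,R^c_m$ in the eigenlines of $\sigma(d_c)$, ordered monotonically by eigenvalue, such that
\begin{equation}\label{eq:nest}
\sum_jR^{c'}_j\subset\sum_j(-1)^{j-1}R^c_j\qquad\text{for all }c'\neq c.
\end{equation}
Since $m$ is odd, it does not matter which monotone order is used.

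\begin{lemma}\label{lem:rays}
Along a path of Hitchin representations with continuously varying equivariant rays, condition \eqref{eq:nest} holds either always or never. Every Hitchin representation has a ray system.
\end{lemma}

\begin{proof}
Condition \eqref{eq:nest} prescribes the signs of matrix entries which, by Lemma~\ref{lem:tp}, never vanish. This proves the first assertion. It also reduces the second one to the case of the symmetric power of a hyperbolic structure.

In that case choose eigenvectors $x,y\in\RR^2$ of the holonomy of $d_c$ such that the open cone they span projects to an interval of $\mathbb{RP}^1$ which misses the limit set. Let $R^c_j$ be spanned by $x^{m-j}y^{j-1}$. These rays do not change if $(x,y)$ is replaced by $(-x,-y)$, so the choice is equivariant. For $c'\neq c$ we can take the vectors $x',y'$ in the cone spanned by $x$ and $-y$. Expanding the monomials in $x',y'$ gives \eqref{eq:nest}.
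\end{proof}

\subsection{Two estimates}
Fix $c,c'\in\Pp$, possibly equal, and eigenbases at $c$ and $c'$ ordered as in Lemma~\ref{lem:tp}. For $g\in F$ with $gc'\neq c$, let $T(g)$ be the matrix which expresses the image under $\sigma(g)$ of the basis at $c'$ in the basis at $c$.

\begin{lemma}\label{lem:entries}
Let $\sigma$ be Hitchin and $m\geq3$. There are $\epsilon,C>0$ such that, if $gc'\neq c$ and $g$ has minimal length in $\langle d_c\rangle g\langle d_{c'}\rangle$, then
\[
\bigl|\log|T(g)_{ij}|\bigr|\leq C(1+|g|),\qquad \prod_j|T(g)_{jj}|\geq e^{\epsilon(1+|g|)}\,|\det T(g)|.
\]
\end{lemma}

\begin{proof}
We claim that the ratios $|T(g)_{ij}|/\|T(g)\|$ are bounded away from zero. None of them vanishes, so it suffices to consider a sequence of such elements with $g_k\to x$ and $g_k^{-1}\to y$ in $\partial F$. By minimality, $x\neq d_c^\pm$ and $y\neq d_{c'}^\pm$. The first column of a matrix $L$ as in (H1) and the last row of $L^{-1}$ have no zero entry. Therefore $\xi^1(x)$ has no zero coordinate in the basis at $c$, and $\xi^{m-1}(y)$ contains no vector of the basis at $c'$. By (H2), no limit of $T(g_k)/\|T(g_k)\|$ has a zero entry, which proves the claim.

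The first inequality follows. Since $|\det T(g)|$ is constant, the claim and (H2) give the second one for all but finitely many $g$. For the remaining ones it follows from Lemma~\ref{lem:tp} and Fischer's inequality, after decreasing $\epsilon$.
\end{proof}

Eigenvalues of a boundary element can merge in a limit of Hitchin representations. The next lemma shows that this cannot happen if the convergence takes place in an eigenbasis.

\begin{lemma}\label{lem:gap}
Let $\sigma_k$ be Hitchin representations converging to $\sigma\colon F\to\SL_m(\RR)$, and let $d=d_c$. If every $\sigma_k(d)$ is a diagonal matrix, then $\sigma(d)$ has $m$ distinct eigenvalues.
\end{lemma}

\begin{proof}
After passing to a subsequence and permuting the basis, the diagonal entries of $\sigma_k(d)$ are decreasing. Let $\lambda_1\geq\dots\geq\lambda_m$ be their limits, and let $E,E'$ be the attracting and repelling flags of $\sigma_k(d)$.

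Let $g\notin\langle d\rangle$. By Lemma~\ref{lem:tp}, the matrix $\sigma_k(g)$ with its columns reversed is totally positive up to signs. It is bounded and has determinant $\pm1$. By Fischer's inequality its leading principal minors stay away from zero. Hence
\begin{equation}\label{eq:transverse}
\sigma(g)E'\text{ is transverse to }E'\text{ for all }g\notin\langle d\rangle.
\end{equation}
Fix such a $g$ and write $\sigma_k(g)E'=L_kE$ with $L_k$ lower unipotent. By \eqref{eq:transverse}, $L_k$ converges to a matrix $L$. Apply (H1) to $d^+,gd^-,d^{-1}gd^-,d^-$. It shows that, after a change of signs of the basis vectors and along a subsequence, the lower unipotent matrices $L_k^{-1}\sigma_k(d)^{-1}L_k\sigma_k(d)$ are totally positive. Their limit $L'$ has nonnegative minors and
\[
L'_{j+1,j}=(\lambda_j/\lambda_{j+1}-1)\,L_{j+1,j}.
\]
By \eqref{eq:transverse} for the element $g^{-1}d^{-1}g$, the flags $LE=\sigma(g)E'$ and $LL'E=\sigma(d^{-1}g)E'$ are transverse. Thus $L'_{m1}>0$. The $2\times2$ minors give $L'_{j+1,1}\leq L'_{j+1,j}L'_{j1}$, whence $L'_{m1}\leq\prod_jL'_{j+1,j}$. So $\lambda_j\neq\lambda_{j+1}$ for all $j$.
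\end{proof}

\section{Order preserving representations}\label{sec:op}

In this section $M$ is a simple graph manifold and $A$ is a pattern on $M$. We first explain the role of the alternating signs.

Let $\rho$ be adapted. The edges with origin $v$ form the set $\Pp$ of $\Sigma_v$. If $e$ goes from $v$ to $w$, then $d_e$ acts on the line $W_{v,i}\cap W_{w,j}$ by
\begin{equation}\label{eq:eigen}
\exp\bigl((\alpha_{w,j}-c_e\alpha_{v,i})/b_e\bigr),
\end{equation}
which is strictly monotone in $j$. Hence the signs in row $i$ of $A^e$ are exactly the signs in \eqref{eq:nest} for the Hitchin representation on $W_{v,i}$. The inclusion $C(e')\subset C(\bar e)$, for $e'\neq e$ with origin $v$, splits into the inclusions
\[
\sum_jR^{e'}_{ij}\subset\sum_jA^e_{ij}R^e_{ij}\qquad\text{in }W_{v,i}.
\]
Thus \emph{an equivariant family of rays with $R^{\bar e}_{ji}=A^e_{ij}R^e_{ij}$ makes $\rho$ order preserving if and only if it induces a ray system on every $W_{v,i}$}. The rows of $A^e$ serve the vertex $v$, and its columns serve $w$.

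\subsection{Openness and closedness}

\begin{lemma}\label{lem:open}
The adapted representations form an open subset $\Uu$ of $\Hom(\G,\SL_n^\pm(\RR))$, and $\Oo_A$ is open and closed in $\Uu$.
\end{lemma}

\begin{proof}
Let $\rho$ be adapted and $\rho'$ close to $\rho$. It suffices to consider finitely many vertices and edges. The spectral subspace $W'_{v,i}$ of $\rho'(t_v)$ for the eigenvalues near $\exp\alpha_{v,i}$ is close to $W_{v,i}$, and it is $\G_v$-invariant since $t_v$ is central. Absolute irreducibility is an open condition, so by Lemma~\ref{lem:tp} and Schur's lemma $t_v$ acts on $W'_{v,i}$ by a scalar. Being Hitchin is open as well. Finally $\dim(W'_{v,i}\cap W'_{w,j})$ is the trace of a product of two commuting projections, hence locally constant. Thus $\Uu$ is open.

Along a path in $\Uu$ a choice of rays can be continued, and by Lemma~\ref{lem:rays} the set $\Oo_A$ is a union of path components of $\Uu$. An open subset of a real algebraic variety is locally path connected, so the lemma follows.
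\end{proof}

The order enters decisively in the next proposition, where it keeps the eigenvalues of the fibers apart.

\begin{prop}\label{prop:closed}
The set $\Oo_A$ is closed in $\Hom(\G,\SL_n^\pm(\RR))$.
\end{prop}

\begin{proof}
Let $\rho_k\in\Oo_A$ converge to $\rho$, and let $\alpha_{v,1}\leq\dots\leq\alpha_{v,N}$ be the limits of the logarithms of the eigenvalues of $\rho_k(t_v)$. We claim that $\alpha_{v,i}<\alpha_{v,i+1}$. Choose an edge $e$ from $v$ to $w$ such that rows $i$ and $i+1$ of $A^e$ overlap, say in column $j$.

Choose $h\in\G_v\setminus\G_e$. Since $\G_e$ has infinite index in $\G_w$, there are $g_0,\dots,g_r\in\G_w\setminus\G_e$ such that the elements $g_lg_0^{-1}$ generate $\G_w$. We have $g_lhe\preceq g_l\bar e\preceq e$. Therefore the matrices $\rho_k(g_lh)$ have nonnegative entries in a basis which spans the cone $C(e)$ of $\rho_k$.

Their sum $P_k$ has spectral radius less than a constant $K$, because $\rho_k$ converges. Let $\mathbf 1$ be the sum of the basis vectors. The vector $u=\sum_{s\geq0}K^{-s}P_k^s\mathbf 1$ has positive coordinates and satisfies $P_ku\leq Ku$ coordinatewise. Rescale the basis so that all coordinates of $u$ equal $1$. Then all entries of the matrices $\rho_k(g_lh)$ lie in $[0,K]$. Their determinants are $\pm1$, so their inverses are bounded too. Consequently, written in these bases, the restrictions of $\rho_k$ to $\G_w$ converge along a subsequence.

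These restrictions are block diagonal, and $\rho_k(d_{\bar e})$ is diagonal. We may thus apply Lemma~\ref{lem:gap} to the block $W_{w,j}$, normalized to have determinant one. By \eqref{eq:eigen}, two of the eigenvalues of $d_{\bar e}$ in this block have limiting ratio $\exp((\alpha_{v,i+1}-\alpha_{v,i})/b_e)$. The claim follows.

The spectral projections of $\rho_k(t_v)$ are polynomials in $\rho_k(t_v)$ whose coefficients, by the claim, converge. Hence $\rho(t_v)$ is diagonalizable, the eigenspaces converge, and Definition~\ref{def:op}(2) holds for $\rho$. On each eigenspace we obtain a positive character times a limit of Hitchin representations. By \eqref{eq:eigen} the boundary elements have distinct eigenvalues in this limit, so it is Hitchin. Thus $\rho\in\Uu$, and $\rho\in\Oo_A$ by Lemma~\ref{lem:open}.
\end{proof}

\subsection{Quasi-isometric embeddings}

\begin{prop}\label{prop:qi}
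Every $\rho\in\Oo_A$ is a quasi-isometric embedding.
\end{prop}

\begin{proof}
We write $\rho(\gamma)$ as a product of nonnegative matrices, and estimate its norm by well chosen terms in the expansion of this product. The constants $\epsilon,C>0$ depend on $\rho$ but not on $\gamma$.

\smallskip\noindent\emph{Frames.}
Choose representatives of the $\G$-orbits of edges, closed under reversal. For each of them choose vectors $z^e_{ij}$ spanning the rays $R^e_{ij}$, with $z^{\bar e}_{ji}=A^e_{ij}z^e_{ij}$, which form a basis $z^e$ of determinant $\pm1$. A \emph{frame} at an edge $e'$ is a pair $(g,e)$, where $e$ is a representative and $ge=e'$. Its basis is $\rho(g)z^e$, and it spans $C(e')$. The distance between the frames $(g_1,e_1)$ and $(g_2,e_2)$ is $|g_1^{-1}g_2|$. The group $\G_{e'}$ acts simply transitively on the frames at $e'$.

Fix a representative $e$ and let $\gamma\in\G$. There is a geodesic edge path $e_0,\dots,e_k$ with $e_0\in\{e,\bar e\}$ and $e_k\in\{\gamma e,\gamma\bar e\}$. Let $v_0,\dots,v_{k+1}$ be its vertices. We choose two frames $f_l^\pm$ at each $e_l$. Put $f_0^-=(1,e_0)$ and $f_k^+=(\gamma,\gamma^{-1}e_k)$. For $1\leq l\leq k$ we can choose $(f_{l-1}^+,f_l^-)$ to be a $\G$-translate of a pair $(f,g_lf')$ of the following kind. The frames $f,f'$ belong to a fixed finite set and sit at edges incident to a vertex $v$, and $g_l\in F_v$ has minimal length in its double coset with respect to the two corresponding boundary subgroups. Let $r_l=1+|g_l|$, the length being taken in $F_v$.

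The element of $\G_{e_l}$ which takes $f_l^-$ to $f_l^+$ can be written as $t_{v_l}^{p_l}t_{v_{l+1}}^{q_l}$ with rational exponents. Set $s_l=q_{l-1}+p_l$ for $0\leq l\leq k+1$, where $q_{-1}=p_{k+1}=0$. Translating the pair $(f_{l-1}^+,f_l^-)$ by a power of $t_{v_l}$, we arrange that $|q_{l-1}|\leq1$ for $1\leq l\leq k$. Adding the distances between consecutive frames gives
\begin{equation}\label{eq:word}
|\gamma|\leq C\Bigl(\sum_{l=1}^kr_l+\sum_{l=0}^{k+1}|s_l|\Bigr).
\end{equation}

\smallskip\noindent\emph{Expansion.}
Up to signs and the order of the indices, the matrix of $\rho(\gamma)$ in the basis $z^e$ is
\[
P=D_0T_1D_1\cdots T_kD_k .
\]
Here $D_l$ expresses the basis of $f_l^+$ in that of $f_l^-$. It is diagonal with entries $\exp(p_l\alpha_{v_l,i}+q_l\alpha_{v_{l+1},j})$. The matrix $T_l$ expresses the basis of $f_l^-$ in that of $f_{l-1}^+$, so $|\det T_l|=1$. It has one block for each space $W_{v_l,i}$, and it is nonnegative because $e_l\preceq e_{l-1}$. We write $T_l(h,i,j)$ for its entry in row $(h,i)$ and column $(i,j)$.

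Call $\mathbf i=(i_0,\dots,i_{k+1})$ \emph{admissible} if each $(i_l,i_{l+1})$ lies in the support of $A^{e_l}$. Every admissible sequence contributes a term to an entry of $P$, and there is no cancellation. Hence
\begin{equation}\label{eq:path}
\log\|P\|\geq\sum_{l=0}^{k+1}s_l\,\alpha_{v_l,i_l}+\sum_{l=1}^k\log T_l(i_{l-1},i_l,i_{l+1}).
\end{equation}
We average this inequality in two ways.

\smallskip\noindent\emph{First average.}
Up to signs and the order of the indices, each block of $T_l$ is a matrix $T(g_l)$ as in Lemma~\ref{lem:entries}, multiplied by the value of a character at $g_l$. The diagonals of these matrices $T(g_l)$ define a bijection from the support of $A^{e_{l-1}}$ to that of $A^{e_l}$. By Definition~\ref{def:pattern}(3) some block has size at least three. So the product of the $n$ entries of $T_l$ selected by this bijection is at least $\exp(\epsilon r_l)$.

Following the bijections we obtain $n$ admissible sequences, which pass exactly once through each position of each support. We average \eqref{eq:path} over them. The first sum disappears, since $\sum_im_{v,i}\alpha_{v,i}=\log\det\rho(t_v)=0$. After decreasing $\epsilon$ we find
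\begin{equation}\label{eq:first}
\log\|P\|\geq\epsilon\sum_lr_l .
\end{equation}

\smallskip\noindent\emph{Second average.}
Let $\pi_l$ be the probability measure on $\{1,\dots,N\}$ obtained from $i\mapsto m_{v_l,i}/n$ by moving the mass $\operatorname{sign}(s_l)/4n$ from $1$ to $2$. There is a probability measure on the support of $A^{e_l}$ with marginals $\pi_l$ and $\pi_{l+1}$. Indeed, start with the uniform measure. Move mass within a column in which the first two rows overlap, and then within a row in which the first two columns overlap. Each move changes only one marginal.

These measures are the two-step distributions of a Markov chain $(i_0,\dots,i_{k+1})$, whose trajectories are admissible. The expectation of $s_l\alpha_{v_l,i_l}$ is $|s_l|(\alpha_{v_l,2}-\alpha_{v_l,1})/4n$. Together with the first inequality of Lemma~\ref{lem:entries}, the expectation of \eqref{eq:path} gives
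\begin{equation}\label{eq:second}
\log\|P\|\geq\epsilon\sum_l|s_l|-C\sum_lr_l .
\end{equation}
By \eqref{eq:first} and \eqref{eq:second}, both sums in \eqref{eq:word} are bounded by a constant multiple of $\log\|P\|$.
\end{proof}

\subsection{Existence and coordinates}

\begin{prop}\label{prop:cell}
The set $\Oo_A$ is not empty if and only if $A$ has a weight system. In this case it is connected, and its quotient by conjugation is a Euclidean space of dimension at least $(n-1)/2$.
\end{prop}

\begin{proof}
The elements $d_e$, $e\in E_v$, add up to zero in $H_1(\Sigma_v)$, and this is the only relation between them. Equation \eqref{eq:weights} says that, for fixed $v$ and $i$, the numbers \eqref{eq:eigen} with $e\in E_v$ and $A^e_{ij}\neq0$ have product one. Taking determinants on $W_{v,i}$, we see that the numbers $\alpha_{v,i}$ of an adapted representation form a weight system.

Conversely, we build all order preserving representations by the following choices, made for each piece and each JSJ torus of $M$.

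(a) Choose a weight system. The weight systems form an open convex cone in a vector space.

(b) For each $v$ and $i$ choose a Hitchin representation $\sigma_{v,i}$ of $F_v$ in dimension $m_{v,i}$ for which the eigenvalues of each $d_e$ are proportional to the numbers \eqref{eq:eigen} with $A^e_{ij}\neq0$. By (H3) the conjugacy classes form a Euclidean space of dimension at least $m_{v,i}-1$.

(c) Choose positive characters $\chi_{v,i}$ of $F_v$ such that $\chi_{v,i}\sigma_{v,i}$ has exactly the boundary eigenvalues \eqref{eq:eigen}, and such that $\prod_i\chi_{v,i}^{m_{v,i}}=1$. The first requirement can be met by \eqref{eq:weights}. The second then holds on the boundary by the normalization of the weights, and can be achieved on $F_v$ by modifying one character. The choices form an affine space of dimension $2(N-1)\operatorname{genus}(\Sigma_v)$.

Letting $t_v$ act by $\exp\alpha_{v,i}$, we obtain a flat bundle over $M_v$ with fiber $V_v=\bigoplus_iW_{v,i}$ and a parallel volume form. We equip each $W_{v,i}$ with a ray system, using Lemma~\ref{lem:rays}.

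(d) For each JSJ torus, represented by an edge $e$ from $v$ to $w$, choose an isomorphism $V_w\to V_v$ of determinant $\pm1$ which maps each ray $R^{\bar e}_{ji}$ to $A^e_{ij}R^e_{ij}$. The group $\G_e$ acts on corresponding lines by positive characters. These agree on the finite index subgroup $\langle t_v,t_w\rangle$, hence on $\G_e$. So the flat bundles glue to a flat bundle over $M$. Its holonomy is order preserving by the observation at the beginning of this section.

Every $\rho\in\Oo_A$ arises in this way, and its conjugacy class determines the data (a), (b), (c). The choices in (d) form a torsor under a vector group, with one factor $\RR^{n-1}$ for each torus. Two of them give conjugate representations if and only if they differ by automorphisms of the $V_v$, that is, by scalars on the $W_{v,i}$. By Definition~\ref{def:pattern}(2) these scalars all have the same sign, which we may take positive. So the conjugacy classes with given data (a), (b), (c) form a torsor under the quotient of the vector group by a linear subspace.

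The construction and its inverse are continuous. Thus the quotient of $\Oo_A$ by conjugation is obtained from an open convex cone by taking a trivial bundle with Euclidean fiber and then two affine bundles. It is therefore a Euclidean space. As $n$ is odd, $\PGL_n(\RR)=\SL_n(\RR)$ is connected, and so is $\Oo_A$.

By (b) the dimension is at least $\sum_i(m_{v,i}-1)=n-N$. Of two consecutive rows which overlap, one contains an entry $-1$ and so has at least three nonzero entries. Hence $n-N\geq N-1$, which gives $n-N\geq(n-1)/2$.
\end{proof}

\subsection{Zariski closures}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Lemma~\ref{lem:open} and Propositions~\ref{prop:closed}, \ref{prop:qi} and \ref{prop:cell}, only (4) remains.

Let $U\subset\CC^n$ be invariant under a finite index subgroup of $\G$. For each $v$ it is invariant under a power of $t_v$, so by Lemma~\ref{lem:tp} it is a sum of some of the complexified spaces $W_{v,i}$. If rows $i$ and $i+1$ of $A^e$ overlap in column $j$, then $W_{w,j}$ meets both $W_{v,i}$ and $W_{v,i+1}$. So $U$ contains all three of these spaces or none. By Definition~\ref{def:pattern}(2), $U=0$ or $U=\CC^n$.

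Assume now that $\Sigma_v$ has positive genus, and let $g\in F_v$ be a nonseparating simple loop. For a dense set of choices in (c), the numbers $\log\chi_{v,i}(g)$ satisfy no rational linear relation other than the multiples of $\sum_im_{v,i}\log\chi_{v,i}(g)=0$. Let $H$ be the identity component of the complex Zariski closure of $\rho(\G_v)$. It is reductive, and the determinants on the $W_{v,i}$ map it onto a torus of dimension $N-1$. So its center has dimension at least $N-1$. By Lemma~\ref{lem:tp} the center acts by scalars on each $W_{v,i}$. Therefore the Lie algebra of $H$ contains all traceless matrices which are scalar on each $W_{v,i}$.

Since $m_{v,1}=1$, one of these is $\operatorname{diag}(n-1,-1,\dots,-1)$. By a theorem of Kostant \cite[Theorem~1.1]{Katz}, the only irreducible Lie subalgebra of $\mathfrak{sl}_n(\CC)$ containing this matrix is $\mathfrak{sl}_n(\CC)$. We apply this to the Lie algebra of the Zariski closure of $\rho(\G)$.
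\end{proof}

\section{Weight systems and nonpositive curvature}\label{sec:weights}

In this section $N=2r+1$, and rows and columns are indexed by $-r,\dots,r$.

\subsection{Vanishing charges}

\begin{proof}[Proof of Corollary~\ref{cor:chargeless}]
Assign to every edge the matrix with entries $(-1)^{r-|i|-|j|}$ for $|i|+|j|\leq r$ and zero otherwise. For $r=1$ this is
\[
\begin{pmatrix}0&1&0\\1&-1&1\\0&1&0\end{pmatrix}.
\]
It is a symmetric alternating sign matrix with $2r^2+2r+1$ nonzero entries, and all rows overlap in the middle column. For $\alpha_{v,i}=i$ both sides of \eqref{eq:weights} vanish. So Theorem~\ref{thm:main} applies.

Now let $r=1$. In the proof of Proposition~\ref{prop:cell} take for $\sigma_{v,0}$ the symmetric square of a hyperbolic structure with boundary lengths $1/|b_e|$, and take $\chi_{v,0}=1$ and $\chi_{v,-1}=\chi_{v,1}^{-1}$. Then $\G_v$ preserves the discriminant on $W_{v,0}$ and a split quadratic form on $W_{v,-1}\oplus W_{v,1}$. We choose the latter to be negative between the two given rays. With respect to suitable generators of the rays $R^e_{ij}$, the sum of the two forms is
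\[
x_{0,0}^2-x_{0,-1}\,x_{0,1}-x_{-1,0}\,x_{1,0}.
\]
This expression is invariant under $x_{ij}\mapsto A^e_{ij}x_{ji}$. So the maps in (d) can be chosen to be isometries, and we obtain $\rho\in\Oo_A$ with values in $\operatorname{O}(3,2)$.

The component of $\Hom(\G,\SO(3,2))$ through $(\det\rho)\rho$ is contained in the projection of $\Oo_A$. For each of its points, the complexified Lie algebra of the Zariski closure is an irreducible subalgebra of $\mathfrak{so}_5(\CC)$. It has rank two, because $\G_e$ has discrete diagonalizable image. So it equals $\mathfrak{so}_5(\CC)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twist}]
A bounding pair map is a product of opposite Dehn twists along two disjoint, nonisotopic, nonseparating curves whose union separates $S$. Its mapping torus is a simple graph manifold with two pieces and two tori. The gluing data $(b_e,c_e)$ are $(1,1)$ and $(-1,1)$, so both charges vanish. Restrict a representation into $\SO(3,2)$ given by Corollary~\ref{cor:chargeless} to the normal subgroup $\pi_1(S)$. The restriction is fixed up to conjugation by the monodromy, and it is Zariski dense because $\mathfrak{so}(3,2)$ is simple.
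\end{proof}

\subsection{The curvature equations}
We use the following criterion, due to Leeb and to Buyalo and Kobel'skii; see \cite{Leeb,BS}. A simple graph manifold has a metric of nonpositive curvature if and only if there is a $\G$-invariant family of scalar products $Q_e=Q_{\bar e}$ on the planes $\G_e\otimes\RR$ such that, for each $v$, the forms $Q_e(\,\cdot\,,t_v)$, $e\in E_v$, are the restrictions of one homomorphism $\G_v\to\RR$. In terms of $a_v=Q_e(t_v,t_v)^{1/2}$ and $x_e=x_{\bar e}=Q_e(t_v,t_w)$, this reads
\begin{equation}\label{eq:npc}
a_v>0,\qquad |x_e|<a_va_{w(e)},\qquad\sum_{e\in E_v}\frac{x_e}{b_e}=k_va_v^2 .
\end{equation}
Moreover, a graph manifold has such a metric as soon as a finite cover does; this follows for instance from \cite{Liu}.

\begin{proof}[Proof of Theorem~\ref{thm:npc}, (2)$\Rightarrow$(3)$\Rightarrow$(1)]
The first implication is trivial. For the second we may assume that $M$ is simple and that $\rho\colon\G\to\SL_n(\RR)$ is a quasi-isometric embedding. Triangularize $\rho(\G_e)$ over $\CC$, with diagonal characters $\lambda_1,\dots,\lambda_n$, and set
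\[
Q_e(g,h)=\sum_i\log|\lambda_i(g)|\,\log|\lambda_i(h)|.
\]
The subgroup $\G_e$ is undistorted in $\G$ \cite{KL}. By the spectral radius formula, $Q_e(g,g)^{1/2}$ is therefore bounded below by a norm on $\G_e\otimes\RR$. So $Q_e$ is positive definite. If $V_\mu$ are the generalized eigenspaces of $\rho(t_v)$, then
\[
g\mapsto\sum_\mu\log|\mu|\,\log\bigl|\det\rho(g)|_{V_\mu}\bigr|
\]
is a homomorphism on $\G_v$ which restricts to $Q_e(\,\cdot\,,t_v)$ on each $\G_e$.
\end{proof}

For the converse we need two kinds of covers. Suppose that $M$ is simple and that all $\Sigma_v$ have positive genus. Choose a nonseparating simple closed curve in each $\Sigma_v$, and count intersections modulo $D$ with the union of the vertical tori over these curves. This defines a cyclic cover $M_D$, which is simple with bases of positive genus. Each piece has connected preimage, and each JSJ torus lifts to $D$ tori with the same $b_e$ and $c_e$. In particular the charges are multiplied by $D$. Covers of the second kind are those induced by covers of the graph $\G\backslash\Tt$.

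\begin{lemma}\label{lem:rational}
A nonpositively curved graph manifold has a simple finite cover, with bases of positive genus, for which \eqref{eq:npc} has a solution in rational numbers.
\end{lemma}

\begin{proof}
Start with a simple cover $M$ with bases of positive genus. The graph of $M_2$ contains a cycle, so it has a connected cover of degree five. We pass to the corresponding manifold. The number of its pieces with nonzero charge is a multiple of five.

Let $(a,x)$ be a real solution of \eqref{eq:npc}. The image of the rational linear map $x\mapsto(\sum_{e\in E_v}x_e/b_e)_v$ is the orthogonal complement of the space of vectors $(\eta_v)$ with $\eta_v+\eta_w=0$ along every edge. This space is zero or is spanned by a vector with entries $\pm1$. So the equations in \eqref{eq:npc} can be solved for $x$ under at most one condition on $a$, namely $\sum_v\eta_vk_va_v^2=0$.

If this quadratic form is nonzero, it is indefinite and has rank at least five. By Meyer's theorem \cite[Chapter~IV]{Serre} its nondegenerate part has a nontrivial rational zero. Projection from this point shows that the rational zeros are dense among the real ones. In all cases we can therefore approximate $a$ by a rational vector satisfying the condition, and then $x$ by a corresponding rational solution. The strict inequalities persist.
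\end{proof}

\subsection{Three matrices}
Let $r\geq3$. Define a matrix $X$ as follows. Put $X_{ij}=1$ if $i,j$ are neighbors in the ordered set $\{-r,\dots,-1,1,\dots,r\}$, put $X_{ii}=-1$ for $0<|i|<r$, put $X_{00}=1$, and let all other entries vanish. Let $Y$ be obtained from $X$ by moving the entries $1$ at $(-1,1)$ and $(0,0)$ to $(-1,0)$ and $(0,1)$. The submatrices of $X$ and $Y$ with indices $-2,\dots,2$ are
\[
\begin{pmatrix}-1&1&0&0&0\\1&-1&0&1&0\\0&0&1&0&0\\0&1&0&-1&1\\0&0&0&1&-1\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}-1&1&0&0&0\\1&-1&1&0&0\\0&0&0&1&0\\0&1&0&-1&1\\0&0&0&1&-1\end{pmatrix}.
\]
Then $X$, $Y$ and $Y^t$ are alternating sign matrices. In each of them row $i$ and column $i$ have $m_i$ nonzero entries, where $m_i=1$ for $i=0,\pm r$ and $m_i=3$ otherwise. Thus $n=6r-3$. The first two rows overlap, as do the last two, and likewise for the columns. Rows $0$ and $1$ overlap in $Y$, rows $-1$ and $0$ overlap in $Y^t$, and all other pairs of consecutive rows overlap in $X$.

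Writing $|X|$ for the matrix of absolute values, we consider the symmetric matrices
\[
K_p=(1-p)\,|X|+\tfrac p2\,|Y|+\tfrac p2\,|Y^t| .
\]
We call a vector $\alpha$ \emph{odd} if $\alpha_{-i}=-\alpha_i$.

\begin{lemma}\label{lem:eigen}
There are rational numbers $p\in(0,1)$ and $\kappa\geq\cos\frac{\pi}{2r-2}$ and a strictly increasing odd vector $\alpha$ such that $(K_p\alpha)_i=\kappa\,m_i\alpha_i$ for all $i$.
\end{lemma}

\begin{proof}
If $\alpha$ is odd then so is $K_p\alpha$, and the equations to be solved are
\begin{equation}\label{eq:rec}
\begin{aligned}
\alpha_{r-1}&=\kappa\alpha_r,\\
\alpha_{i-1}+\alpha_i+\alpha_{i+1}&=3\kappa\alpha_i\qquad(1<i<r),\\
\alpha_2+\tfrac p2\alpha_1&=3\kappa\alpha_1.
\end{aligned}
\end{equation}
For $0<\theta<\pi/2$ put
\[
\kappa=\frac{1+2\cos\theta}3,\qquad\delta=\arctan\Bigl(\frac13\tan\frac\theta2\Bigr),\qquad u_k=\cos(k\theta-\delta).
\]
Then $0<\delta<\theta/2$, $u_1=\kappa u_0$ and $u_{k-1}+u_k+u_{k+1}=3\kappa u_k$. Hence \eqref{eq:rec} is solved by
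\[
\alpha_i=u_{r-i}\quad(1\leq i\leq r),\qquad p=\frac{2(u_{r-1}+u_r)}{u_{r-1}} .
\]
If $\kappa$ is rational, then so are the ratios $u_k/u_0$ and $p$.

Let $\psi(\theta)=(r-\frac12)\theta-\delta$, so that $u_{r-1}+u_r=2\cos\psi\cos\frac\theta2$. Since $\psi(\theta)>(r-1)\theta$, the smallest positive solution $\theta_0$ of $\psi=\pi/2$ is less than $\pi/(2r-2)$. For $\theta\leq\theta_0$ we have $u_0>u_1>\dots>u_{r-1}>0$. As $\theta$ increases to $\theta_0$, the number $p$ is positive and tends to zero. It remains to choose $\theta$ slightly below $\theta_0$ with $\kappa$ rational, and to note that $\kappa\geq\cos\theta$.
\end{proof}

\subsection{Construction of the pattern}

\begin{proof}[Proof of Theorem~\ref{thm:npc}, (1)$\Rightarrow$(2)]
We may assume that $M$ is as in Lemma~\ref{lem:rational}, with rational solution $(a,x)$. The numbers $\omega_e=x_e/(a_va_w)$ are rational, lie in $(-1,1)$, and satisfy
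\begin{equation}\label{eq:omega}
\sum_{e\in E_v}\frac{\omega_e\,a_{w(e)}}{b_e}=k_va_v .
\end{equation}
For all large $r$, the number $\kappa$ of Lemma~\ref{lem:eigen} exceeds every $|\omega_e|$. Let $J$ be the permutation matrix of $i\mapsto-i$. For each JSJ torus of $M$ pick an edge $e$ representing it, and give the six alternating sign matrices
\[
X,\ Y,\ Y^t\qquad\text{and}\qquad XJ,\ YJ,\ Y^tJ
\]
the respective proportions
\[
\tfrac12\bigl(1+\tfrac{\omega_e}\kappa\bigr)\bigl(1-p,\tfrac p2,\tfrac p2\bigr)\qquad\text{and}\qquad\tfrac12\bigl(1-\tfrac{\omega_e}\kappa\bigr)\bigl(1-p,\tfrac p2,\tfrac p2\bigr).
\]
These are positive rational numbers with sum one. Let $D$ be a common denominator for all tori and let $M'=M_D$. Distribute the six matrices over the $D$ lifts of $e$ in these proportions, and assign the transposes to the reversed edges. Since $X$, $Y$ and $Y^t$ all occur at every vertex, the result is a pattern $A$ on $M'$ with $n=6r-3$.

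The average of the matrices $|A^{e'}|$ over the lifts $e'$ of $e$ is
\[
\tfrac12\bigl(1+\tfrac{\omega_e}\kappa\bigr)K_p+\tfrac12\bigl(1-\tfrac{\omega_e}\kappa\bigr)K_pJ .
\]
The vectors $\alpha$ and $(m_i\alpha_i)_i$ are odd and $K_p$ is symmetric. So by Lemma~\ref{lem:eigen} both this matrix and its transpose send $\alpha$ to $\omega_e(m_i\alpha_i)_i$.

Put $\alpha_{v,i}=a_v\alpha_i$. These numbers increase with $i$ and satisfy $\sum_im_i\alpha_{v,i}=0$. The charges of $M'$ are $Dk_v$, so \eqref{eq:weights} for $M'$ becomes
\[
D\sum_{e\in E_v}\frac{\omega_e\,a_{w(e)}}{b_e}\,m_i\alpha_i=Dk_v\,m_i\,a_v\alpha_i ,
\]
where $E_v$ refers to $M$. This holds by \eqref{eq:omega}. Thus $A$ has a weight system, and by Theorem~\ref{thm:main} the projection of $\Oo_A$ to $\Hom(\pi_1(M'),\SL_n(\RR))$ is the required component.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Barbot} T.~Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. \textbf{101} (2015).

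\bibitem{BBHIW1} G.~Ben Simon, M.~Burger, T.~Hartnick, A.~Iozzi, and A.~Wienhard, \emph{On weakly maximal representations of surface groups}, J. Differential Geom. \textbf{105} (2017); arXiv:1305.2620.

\bibitem{BBHIW2} G.~Ben Simon, M.~Burger, T.~Hartnick, A.~Iozzi, and A.~Wienhard, \emph{On order preserving representations}, J. Lond. Math. Soc. \textbf{94} (2016); arXiv:1601.02232.

\bibitem{Benoist3} Y.~Benoist, \emph{Convexes divisibles III}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem{Benoist4} Y.~Benoist, \emph{Convexes divisibles IV}, Invent. Math. \textbf{164} (2006).

\bibitem{BK} J.~Beyrer and F.~Kassel, \emph{$\mathbb H^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem{BD} F.~Bonahon and G.~Dreyer, \emph{Parameterizing Hitchin components}, Duke Math. J. \textbf{163} (2014).

\bibitem{BT} J.-P.~Burelle and N.~Treib, \emph{Schottky presentations of positive representations}, Math. Ann. \textbf{382} (2022).

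\bibitem{BIW} M.~Burger, A.~Iozzi, and A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. \textbf{172} (2010).

\bibitem{BS} S.~Buyalo and P.~Svetlov, \emph{Topological and geometric properties of graph-manifolds}, St. Petersburg Math. J. \textbf{16} (2005).

\bibitem{Douba} S.~Douba, \emph{Proper CAT(0) actions of unipotent-free linear groups}, Proc. Amer. Math. Soc. \textbf{151} (2023).

\bibitem{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} (2006).

\bibitem{Hitchin} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology \textbf{31} (1992).

\bibitem{KL} M.~Kapovich and B.~Leeb, \emph{$3$-manifold groups and nonpositive curvature}, Geom. Funct. Anal. \textbf{8} (1998).

\bibitem{Katz} N.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton University Press, 1990.

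\bibitem{Labourie} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. \textbf{165} (2006).

\bibitem{LM} F.~Labourie and G.~McShane, \emph{Cross ratios and identities for higher Teichm\"uller--Thurston theory}, Duke Math. J. \textbf{149} (2009).

\bibitem{Leeb} B.~Leeb, \emph{$3$-manifolds with(out) metrics of nonpositive curvature}, Invent. Math. \textbf{122} (1995).

\bibitem{Liu} Y.~Liu, \emph{Virtual cubulation of nonpositively curved graph manifolds}, J. Topol. \textbf{6} (2013).

\bibitem{Lusztig} G.~Lusztig, \emph{Total positivity in reductive groups}, Lie theory and geometry, Progr. Math. 123, Birkh\"auser, 1994.

\bibitem{MRR} W.~Mills, D.~Robbins, and H.~Rumsey, \emph{Alternating sign matrices and descending plane partitions}, J. Combin. Theory Ser. A \textbf{34} (1983).

\bibitem{Pinkus} A.~Pinkus, \emph{Totally positive matrices}, Cambridge Tracts in Math. 181, Cambridge University Press, 2010.

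\bibitem{Serre} J.-P.~Serre, \emph{A course in arithmetic}, Grad. Texts in Math. 7, Springer, 1973.

\bibitem{Wang} S.~Wang, \emph{Representations of surface groups and right-angled Artin groups in higher rank}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem{WienhardMCG} A.~Wienhard, \emph{The action of the mapping class group on maximal representations}, Geom. Dedicata \textbf{120} (2006).

\bibitem{Wienhard} A.~Wienhard, \emph{An invitation to higher Teichm\"uller theory}, Proceedings of the ICM, Rio de Janeiro, 2018; arXiv:1803.06870.

\bibitem{Zhang} T.~Zhang, \emph{Degeneration of Hitchin representations along internal sequences}, Geom. Funct. Anal. \textbf{25} (2015).

\end{thebibliography}

\end{document}
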